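\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb R}
\newcommand{\pat}{\partial_t}
\newcommand{\pax}{\partial_x}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newtheorem{lem}{Lemma}
\newtheorem{teo}{Theorem}
\newtheorem{corol}{Corollary}

\title[Blow-up for fractional KdV]{On finite time blow-up for the fractional Korteweg-de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the fractional Korteweg-de Vries equation $\pat u+u\pax u=\pax\Lambda^\alpha u$ on the line. For $0<\alpha\le 1/5$, we prove that all Schwartz initial data with negative energy lead to blow-up in finite time. The blow-up persists under small perturbations in $H^2$, and for large data it occurs on the time scale of the Burgers equation. Singularity formation has been conjectured for $0<\alpha\le1/2$, but earlier proofs require $\alpha\le0$. Our argument pairs the solution with a background profile built from the solution itself, and leads to a Riccati inequality for the ratio of a weighted energy to a weighted mass.
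\end{abstract}

\maketitle

\section{Introduction}
This paper is concerned with singularities of real solutions $u(x,t)$, $x\in\RR$, of the fractional Korteweg-de Vries (fKdV) equation
\begin{equation}\label{fKdV}
\pat u+u\pax u=\pax\Lambda^\alpha u,\qquad u(x,0)=u_0(x),
\end{equation}
where $\Lambda^\alpha$ is the Fourier multiplier with symbol $|\xi|^\alpha$. Our results hold for
\begin{equation}\label{range}
0<\alpha\le 1/5 .
\end{equation}

Equation \eqref{fKdV} is the KdV equation if $\alpha=2$, the Benjamin-Ono equation if $\alpha=1$, and the inviscid Burgers equation in a moving frame if $\alpha=0$. Smooth solutions conserve the mass $\int u^2dx$ and the energy
\[
E(u)=\int_\RR\Big(\frac12|\Lambda^{\alpha/2}u|^2-\frac16u^3\Big)dx,
\]
and the equation is invariant under the scaling
\begin{equation}\label{scaling}
u^\lambda(x,t)=\lambda^{-\alpha}u\big(x/\lambda,\,t/\lambda^{1+\alpha}\big).
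\end{equation}
The mass is critical for $\alpha=1/2$ and the energy for $\alpha=1/3$.

Linares, Pilod and Saut \cite{LPS} and Klein and Saut \cite{KS} proposed \eqref{fKdV} as a test of how much dispersion is needed to prevent the breakdown of Burgers solutions. Scaling and numerical simulations led to the conjecture that solutions are global for $\alpha>1/2$, and that large solutions blow up in finite time for $0<\alpha\le1/2$. For the first part, see \cite{MPV}. We address the second.

Blow-up is well understood for $-1\le\alpha<0$. It was proved by Castro, C\'ordoba and Gancedo \cite{CCG}, and wave breaking was established in \cite{HT,Hur,SW,OP}; see also the recent papers \cite{BNR,SW2}. In that range the linear term has order less than one, and it is a perturbation of a forming shock. For $\alpha>0$ it dominates the nonlinearity at small scales. To our knowledge, no singular solution evolving from smooth data has been obtained for any $\alpha>0$ (see the discussion in \cite{MX}). For KdV-type equations with other nonlinearities, blow-up has been proved near a solitary wave, at or near mass criticality \cite{MM,MP,Lan}. That approach is not available here, since \eqref{fKdV} has no finite energy solitary waves for $\alpha\le1/3$ \cite{LPS}.

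We prove that, in the range \eqref{range}, every $u_0\in H^2(\RR)$ with $E(u_0)<0$ and mild decay as $x\to+\infty$ blows up in finite time, and so do all nearby data (see Theorem~\ref{negative}). This is an analog of Glassey's theorem for the nonlinear Schr\"odinger equation \cite{Glassey}. If $\int U^3dx>0$ and $A$ is large, the lifespan for $u_0=AU$ is of exact order $1/A$ (see Corollary~\ref{large}). We do not reach the range $1/5<\alpha\le1/2$, and we do not determine whether $u$ itself becomes unbounded.

Our argument has a parallel in the treatment of a nonlocal Kuramoto-Sivashinsky equation by Granero-Belinch\'on and Hunter \cite{GH}. They control a fractional term of the wrong sign by separating the near and far parts of its kernel and, following \cite{NST,Goodman}, by pairing the solution with a background profile that moves with it. The pairing turns the Burgers term, which is invisible in the $L^2$ balance, into a term with a definite sign. We use a similar pairing to force a singularity rather than to bound the solution. After removing the far part of the kernel, we are left with a function $v$ that decays exponentially on the right, and we pair it with the profile
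\begin{equation}\label{profile}
s(x,t)=e^x\int_x^\infty v^2(y,t)\,dy .
\end{equation}
The Burgers term then produces $\frac16\int e^xv^4dx$. This is what we need to complete a Riccati inequality for the ratio of the weighted energy and the weighted mass. The maximum principle of \cite{GH} plays no role.

Three other ingredients have precedents. Exponential weights for KdV go back to Kato \cite{Kato}. Comparing the transport of mass with the transport of energy is Tao's idea for the defocusing generalized KdV equation \cite{Tao}. The functional $\int sv\,dx$ is a weighted form of the interaction functionals of compensated compactness \cite{Tartar,GP,GJO}.

The paper is arranged as follows. Section~\ref{sec:cubic} contains a cubic inequality for the dispersive term, and Section~\ref{sec:far} removes the far part of the kernel. We derive the weighted estimates in Section~\ref{sec:weighted} and prove blow-up in Section~\ref{sec:blowup}. The standard facts that we quote are collected in the Appendix.

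\section{A cubic inequality}\label{sec:cubic}
We assume \eqref{range} from now on. Constants $C$, and those implied by $O(\cdot)$, depend only on $\alpha$ unless we say otherwise. In double integrals we write
\[
z=x-y,\qquad \delta w=w(x)-w(y),
\]
and $w_{[x,y]}$ is the mean of $w$ over the interval with endpoints $x$ and $y$. With the constant $c_s$ of Lemma~\ref{kernel}, we set $j_0(z)=c_\alpha|z|^{-1-\alpha}$ and
\[
G_w(x,y)=(\delta w)^2\big[(1+\alpha)w_{[x,y]}+w(x)+w(y)\big],\qquad
\cT(w)=\frac12\iint j_0(z)\,G_w\,dxdy .
\]
The form $\cT$ will be the price that we pay for using the profile \eqref{profile}. We first express it through the moments
\[
\mu_p(\ell)=\int_\RR\big(w_{[x,x+\ell]}\big)^pdx,\qquad \mu_p(0)=\int_\RR w^pdx .
\]

\begin{lem}\label{moments}
Let $w\in C_c^\infty(\RR)$, $0<s<1$, and $g(s)=s/[(1+s)(2+s)c_s]$. Then
\begin{align*}
\int_0^\infty\frac{\mu_2(0)-\mu_2(\ell)}{\ell^{1+s}}\,d\ell&=\frac{g(s)}{s}\,\|\Lambda^{s/2}w\|_{L^2}^2,\\
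\int_0^\infty\frac{\mu_3(0)-\mu_3(\ell)}{\ell^{1+\alpha}}\,d\ell&=\frac{3g(\alpha)}{\alpha(3+\alpha)}\,\cT(w).
\end{align*}
\end{lem}
\begin{proof}
Let $\varphi_\ell(x)=\int_x^{x+\ell}w$ and $A_p(\ell)=\ell^p(\mu_p(0)-\mu_p(\ell))$, for $p=2,3$. We differentiate $\int\varphi_\ell^p\,dx$ once, translate $x$ by $\ell$, and differentiate again. This gives
\[
A_p''(\ell)=p(p-1)\Big[\ell^{p-2}\mu_p(0)-\int_\RR\varphi_\ell^{p-2}(x)\,w(x)w(x+\ell)\,dx\Big].
\]
For $i=0,1,2$, the derivative $A_p^{(i)}$ is $O(\ell^{p+1-i})$ as $\ell\to0$ and $O(\ell^{p-i})$ as $\ell\to\infty$, with constants that depend on $w$. Two integrations by parts therefore give
\begin{equation}\label{parts}
\int_0^\infty\frac{A_p''(\ell)}{\ell^{p-1+s}}\,d\ell=(p-1+s)(p+s)\int_0^\infty\frac{\mu_p(0)-\mu_p(\ell)}{\ell^{1+s}}\,d\ell .
\end{equation}
Since $A_2''(\ell)=\int(w(x+\ell)-w(x))^2dx$, the first formula follows from Lemma~\ref{kernel}.

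For the second, let
\[
B(\ell)=\int_\RR\varphi_\ell(x)\big(w^2(x)+w^2(x+\ell)\big)dx-2\ell\mu_3(0).
\]
With $y=x+\ell$, we have
\[
\int_\RR(\delta w)^2\varphi_\ell\,dx=B+\frac13A_3'',\qquad
\int_\RR(\delta w)^2\big(w(x)+w(y)\big)dx=-B' .
\]
Hence
\[
\cT(w)=c_\alpha\int_0^\infty\Big[\frac{1+\alpha}{3}\,\frac{A_3''}{\ell^{2+\alpha}}-\Big(\frac{B}{\ell^{1+\alpha}}\Big)'\Big]d\ell .
\]
The last term integrates to zero, because $B$ is of order $\ell^3$ at zero and of order $\ell$ at infinity. We conclude by \eqref{parts}.
\end{proof}

The size of the constant in the next lemma matters. The proof uses the familiar computation of moments for a dyadic martingale.

\begin{lem}\label{cubic}
There is a constant $\sigma_\alpha<\sqrt{6+5\alpha}$ such that
\[
\cT(w)\le\sigma_\alpha\,\big\|\tfrac12w^2\big\|_{L^2}\|\Lambda^\alpha w\|_{L^2}\qquad\mbox{for all $w\in C_c^\infty(\RR)$}.
\]
\end{lem}
\begin{proof}
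\textbf{Step 1: Halving the intervals.} Let $U=w_{[x,x+\ell]}$, and write the means of $w$ over the two halves of $[x,x+\ell]$ as $U+d$ and $U-d$. Then
\[
\mu_p(\ell/2)=\frac12\int_\RR\big[(U+d)^p+(U-d)^p\big]dx ,
\]
so the differences $\Delta_p(\ell)=\mu_p(\ell/2)-\mu_p(\ell)$ are
\[
\Delta_2=\int d^2dx,\qquad \Delta_3=3\int Ud^2dx,\qquad \Delta_4=\int(6U^2d^2+d^4)\,dx .
\]
The Cauchy-Schwarz inequality in $x$ gives $\Delta_3^2\le\frac32\Delta_2\Delta_4$. Applying it again in $\ell$, we get
\begin{equation}\label{CS}
\Big(\int_0^\infty\frac{\Delta_3}{\ell^{1+\alpha}}\,d\ell\Big)^2\le\frac32\int_0^\infty\frac{\Delta_4}{\ell}\,d\ell\int_0^\infty\frac{\Delta_2}{\ell^{1+2\alpha}}\,d\ell .
\end{equation}
Since $\mu_4(\ell)\to0$ as $\ell\to\infty$, the integral of $\Delta_4/\ell$ equals $\mu_4(0)\log2$. For $p=2,3$, a change of variable gives
\[
\int_0^\infty\frac{\Delta_p}{\ell^{1+s}}\,d\ell=(1-2^{-s})\int_0^\infty\frac{\mu_p(0)-\mu_p(\ell)}{\ell^{1+s}}\,d\ell .
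\]
Thus \eqref{CS} and Lemma~\ref{moments} prove the inequality with
\[
\sigma_\alpha^2=\frac23(3+\alpha)^2\,(\vartheta\coth\vartheta)\,\frac{g(2\alpha)}{g(\alpha)^2},\qquad \vartheta=\frac{\alpha\log2}{2}.
\]

\textbf{Step 2: The constant.} From the formula for $c_s$,
\[
g(s)=\frac{\sqrt\pi\,\Gamma(1-s/2)}{(2+s)\,2^s\,\Gamma((3+s)/2)},\qquad g(0)=1,
\]
and therefore
\[
(\log g)''(s)=\frac1{(2+s)^2}+\sum_{n\ge0}\Big[\frac1{(2n+2-s)^2}-\frac1{(2n+3+s)^2}\Big].
\]
For $0\le s\le2/5$ the terms of this alternating series decrease in absolute value, so
\[
(\log g)''(s)\le\frac1{(2+s)^2}+\frac1{(2-s)^2}-\frac1{(3+s)^2}+\frac1{(4-s)^2}.
\]
The right-hand side increases with $s$ and is less than $0.555$ at $s=2/5$. Hence $g(2\alpha)/g(\alpha)^2\le\exp(0.555\alpha^2)$. Also, $\vartheta\coth\vartheta\le1+\vartheta^2/3\le\exp(0.041\alpha^2)$. For $\alpha\le1/5$ we have $\exp(0.6\alpha^2)\le1+0.61\alpha^2$ and $\frac23(3+\alpha)^2\le6.83$, so
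\[
\sigma_\alpha^2\le6+4\alpha+\Big(\frac23+6.83\cdot0.61\Big)\alpha^2<6+4\alpha+5\alpha^2\le6+5\alpha .\qedhere
\]
\end{proof}

\section{Separation of the far field}\label{sec:far}
Solutions of \eqref{fKdV} do not keep exponential decay, because $j_0$ has algebraic tails. In this section we move the effect of these tails into a smooth remainder.

Fix a smooth even function $\chi$, nonincreasing in $|z|$, with $\chi=1$ for $|z|\le1/2$ and $\chi=0$ for $|z|\ge1$. Let $j=\chi j_0$, $k=(1-\chi)j_0$, $c_0=\int k$, and
\[
Lw(x)=c_0w(x)+\int_\RR j(x-y)\big(w(x)-w(y)\big)dy .
\]
The operator $L$ is symmetric and commutes with $\pax$, and $\Lambda^\alpha w=Lw-k*w$. All derivatives of $k$ are integrable.

\begin{lem}\label{flux}
Let $\omega=1$ or $\omega=e^x$. Suppose that $\Phi$ and all its derivatives are bounded by multiples of $\omega$, and that $w$ and all its derivatives belong to $L^2(\omega\,dx)$. Then
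\[
2\int_\RR\Phi\,w\,\pax Lw\,dx=\frac12\iint\delta\Phi\;j'(z)\,(\delta w)^2dxdy-\int_\RR w^2L\Phi'\,dx .
\]
\end{lem}
\begin{proof}
Suppose first that $j$ is smooth, so that $Lw=\nu w-j*w$ with $\nu=c_0+\int j$. Since $j'$ is odd, the left-hand side equals
\[
-\nu\int_\RR\Phi'w^2dx-\iint\delta\Phi\;j'(z)\,w(x)w(y)\,dxdy .
\]
We insert $2w(x)w(y)=w^2(x)+w^2(y)-(\delta w)^2$ and use $\int\delta\Phi\,j'(x-y)\,dy=-j*\Phi'(x)$. This gives the identity. For the actual kernel, we approximate $j$ by smooth even kernels $j_\eta$ that agree with it for $|z|\ge\eta$ and satisfy $|j_\eta|+|zj_\eta'|\le Cj_0$, and we use dominated convergence.
\end{proof}

We denote the lifespan of the solution of \eqref{fKdV} by $T_*$ (see Lemma~\ref{local}).

\begin{lem}\label{split}
Let $u_0=v_0+r_0$, where $v_0,r_0\in H^\infty(\RR)$, $v_0\ne0$, and $v_0$ vanishes for large positive $x$. Set
\begin{equation}\label{defM}
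M=1+\|v_0\|_{L^2}+\|r_0\|_{H^2}.
\end{equation}
There is a constant $t_1>0$, depending only on $\alpha$, such that for $0\le t<T=\min\{T_*,t_1/M\}$ we can write $u=v+r$, where $v(0)=v_0$,
\begin{equation}\label{veq}
\pat v+v\pax v+\pax(rv)=\pax Lv,\qquad \|v\|_{L^2}+\|r\|_{H^2}\le5M .
\end{equation}
Moreover, $v(t)\ne0$, and $v$, $r$, $e^{x/2}v$ belong to $C^1([0,T),H^n)$ for every $n$.
\end{lem}
\begin{proof}
We define $r$ by
\[
\pat r+r\pax r=\pax Lr-k'*u,\qquad r(0)=r_0 .
\]
By conservation of mass, $\|k'*u\|_{H^n}\le C_nM$ for every $n$. Lemma~\ref{local} gives
\[
\frac{d}{dt}\|r\|_{H^2}\le C\|r\|_{H^2}^2+CM .
\]
Hence, for a suitable $t_1$, the function $r$ is smooth on $[0,T)$ and $\|r\|_{H^2}\le2M$. Then $v=u-r$ satisfies \eqref{veq}. Since $\frac{d}{dt}\|v\|_{L^2}^2=-\int v^2\pax r\,dx$, it never vanishes identically.

To prove the decay, let $\psi_\eta=e^x/(1+\eta e^x)$ with $\eta>0$. This function is increasing, and $|\psi_\eta'|+|L\psi_\eta'|\le C\psi_\eta$ uniformly in $\eta$. Since $zj'(z)\le0$, Lemma~\ref{flux} gives
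\[
2\int_\RR\psi_\eta w\,\pax Lw\,dx\le C\int_\RR\psi_\eta w^2dx\qquad\mbox{for $w\in H^\infty$}.
\]
We write the equation as $\pat v+u\pax v+v\pax r=\pax Lv$, differentiate it $i\le n$ times, and multiply by $\psi_\eta\pax^iv$. On a compact subinterval of $[0,T)$, all derivatives of $u$ and $r$ are bounded. Gronwall's inequality therefore bounds $\sum_{i\le n}\int\psi_\eta|\pax^iv|^2dx$ independently of $\eta$. Letting $\eta\to0$, we find that $e^{x/2}v$ is locally bounded in time in every $H^n$. The regularity in time then follows from the equation.
\end{proof}

\section{Weighted estimates}\label{sec:weighted}
In this section $v$ and $r$ are the functions of Lemma~\ref{split}. We denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the inner product and norm of $L^2(e^xdx)$. Convolution with an integrable kernel supported in $[-1,1]$ is bounded on this space. We set
\begin{gather*}
f=\tfrac12v^2,\qquad Q=Lv,\qquad P=f-Q,\qquad D^2=\|f\|^2+\|Q\|^2,\\
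m=\|v\|^2,\qquad a=\langle v,f\rangle,\qquad b=\langle v,Q\rangle,\qquad W=\frac a3-\frac b2 .
\end{gather*}
Thus $m$ is the weighted mass, $-W$ is the weighted energy, and $\pat v=-\pax(P+rv)$.

Let $J(x,y)=\frac12(e^x+e^y)j(z)$. The identity
\[
\delta(e^xv)\,\delta v=\tfrac12(e^x+e^y)(\delta v)^2+\tfrac12\delta(e^x)\,\delta(v^2)
\]
and polarization give
\begin{equation}\label{form}
\frac12\big(\langle w,Lv\rangle+\langle v,Lw\rangle\big)=\frac12\iint J\,\delta v\,\delta w\,dxdy+\gamma\langle v,w\rangle,
\end{equation}
where $\gamma=c_0-\frac12\int j(z)(\cosh z-1)\,dz\ge 2c_\alpha/\alpha-c_\alpha>0$. In particular,
\begin{equation}\label{bK}
b=K+\gamma m,\qquad K=\frac12\iint J\,(\delta v)^2dxdy\ge0 .
\end{equation}
Together with the Cauchy-Schwarz inequality, this gives
\begin{equation}\label{lower}
|a|+b+m+\int_\RR e^x|v|^3dx\le CD\sqrt m .
\end{equation}
The errors below will be measured by
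\[
R=MD\sqrt m+M^2m .
\]

\subsection{Mass and energy}

\begin{lem}\label{balance}
We have
\begin{align}
\frac{dm}{dt}&=\frac43a-(1+\alpha)b+O(Mm),\label{mass}\\
\frac{dW}{dt}&=\frac12\big\langle f-Q,\;f-(1+\alpha)Q\big\rangle+O(R).\label{energy}
\end{align}
\end{lem}
\begin{proof}
\textbf{Step 1: The mass.} From \eqref{veq} and Lemma~\ref{flux} with $\Phi=e^x$,
\[
\frac{dm}{dt}=\frac43a+\int_\RR e^x(r-\pax r)v^2dx+\frac12\iint(e^x-e^y)j'(z)(\delta v)^2dxdy+O(m).
\]
Here $e^x-e^y=(e^x+e^y)\tanh(z/2)$, and the function $2\tanh(z/2)j'(z)+(1+\alpha)j(z)$ is bounded and supported in $[-1,1]$. The double integral term is therefore $-(1+\alpha)K+O(m)$, and \eqref{mass} follows from \eqref{bK}.

\textbf{Step 2: The main part of the energy.} We have
\[
L(e^xv)=e^x(Q+\beta*v),\qquad \beta(z)=(1-e^{-z})j(z),
\]
and $\beta$ is integrable. Hence
\begin{equation}\label{dW}
\frac{dW}{dt}=\big\langle\pat v,\,P-\tfrac12\beta*v\big\rangle=-\big\langle\pax P+\pax(rv),\,P-\tfrac12\beta*v\big\rangle .
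\end{equation}
After an integration by parts, the term $\pax P$ contributes
\[
\tfrac12\|P\|^2-\tfrac12\big\langle P,\;\beta*v+\pax(\beta*v)\big\rangle .
\]
Moreover,
\[
\pax(\beta*v)(x)=\int_\RR\beta'(z)\big(v(x-z)-v(x)\big)dz,
\]
and $\beta'+\alpha j$ is $O(|z|^{-\alpha})$ and supported in $[-1,1]$. Thus $\|\pax(\beta*v)-\alpha Q\|\le C\sqrt m$, and the contribution is $\frac12\langle P,P-\alpha Q\rangle+O(D\sqrt m)$.

\textbf{Step 3: The terms containing $r$.} Recall that $\|r\|_{W^{1,\infty}}\le CM$. An integration by parts and \eqref{lower} show that $\langle\pax(rv),f\rangle=O(R)$. Also, $\langle v\pax r,Q+\frac12\beta*v\rangle=O(R)$. The remaining term in \eqref{dW} is $\langle r\pax v,Q+\frac12\beta*v\rangle$, which is the left-hand side of \eqref{form} with $w=r\pax v$. For this $w$,
\[
\delta v\,\delta w=\tfrac12\big(r(x)\pax+r(y)\partial_y\big)(\delta v)^2 ,
\]
so the term equals
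\[
-\frac14\iint\big[\pax(r(x)J)+\partial_y(r(y)J)\big](\delta v)^2dxdy+O(Mm).
\]
In the bracket, $j'$ appears only through $(r(x)-r(y))j'(z)$. The bracket is therefore bounded by $CM(J+e^x\mathbf 1_{|z|\le1})$, and the term is $O(M(K+m))=O(R)$.
\end{proof}

\subsection{The background profile}
The quadratic form in \eqref{energy} is indefinite: it is negative when $f$ lies between $Q$ and $(1+\alpha)Q$. We correct it with the profile \eqref{profile}. Let
\[
I=\int_\RR s\,v\,dx=\int_\RR\Phi\,v^2dx,\qquad \Phi(x,t)=\int_{-\infty}^xe^yv(y,t)\,dy .
\]

\begin{lem}\label{background}
We have $|I|\le CMm$ and
\[
\frac{dI}{dt}\ge\frac23\|f\|^2+2\langle f,Q\rangle-\sqrt{6+5\alpha}\,\|f\|\,\|Q\|-CR .
\]
\end{lem}
\begin{proof}
\textbf{Step 1: The time derivative.} Since $|\Phi|\le e^x\|v\|_{L^2}\le5Me^x$, the bound for $I$ holds. From the equation,
\[
\pat\Phi=-e^x(P+rv)+\int_{-\infty}^xe^y(f-Lv+rv)\,dy .
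\]
The last integral is $O(M^2e^x)$. For the term $Lv$, we see this by moving $L$ onto the function $y\mapsto e^y\mathbf 1_{y<x}$, whose $H^\alpha$-norm is $Ce^x$ because $\alpha<1/2$. Therefore
\[
\int_\RR v^2\pat\Phi\,dx=-2\|f\|^2+2\langle f,Q\rangle+O(R).
\]
Next, we have $-2\int\Phi v^2\pax v\,dx=\frac23\int e^xv^4dx=\frac83\|f\|^2$ and
\[
-2\int_\RR\Phi v\,\pax(rv)\,dx=\int_\RR\big(e^xrv-\Phi\,\pax r\big)v^2dx=O(R).
\]
Adding these terms, we obtain
\begin{equation}\label{dI}
\frac{dI}{dt}=\frac23\|f\|^2+2\langle f,Q\rangle-\cS+O(R),\qquad \cS=-2\int_\RR\Phi\,v\,\pax Lv\,dx .
\end{equation}

\textbf{Step 2: The dispersive term.} By Lemma~\ref{flux} with $\Phi'=e^xv$,
\[
\cS=-\frac12\iint zj'(z)\,\Phi'_{[x,y]}\,(\delta v)^2dxdy+\frac12\iint j(z)\,\delta(v^2)\,\delta(\Phi')\,dxdy+2c_0a .
\]
Let $\Theta=|v(x)|^3+|v(y)|^3+(|v|^3)_{[x,y]}$. By \eqref{lower},
\begin{equation}\label{theta}
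\iint_{|z|<1}e^x|z|^{-\alpha}\,\Theta\,dxdy\le C\int_\RR e^x|v|^3dx\le CD\sqrt m .
\end{equation}
In the formula for $\cS$, we freeze the exponential in $\Phi'$ at the point $x$. We also replace $-zj'$ by $(1+\alpha)j_0$ and $j$ by $j_0$ for $|z|<1$, which changes nothing for $|z|\le1/2$. Each error is controlled by \eqref{theta}, so
\begin{equation}\label{SG}
\cS=\frac12\iint_{|z|<1}e^xj_0(z)\,G_v\,dxdy+O(D\sqrt m).
\end{equation}

\textbf{Step 3: Localization.} For $\zeta\in C_c^\infty(0,1)$ with $0\le\zeta\le1$, let $\gamma_p=\int e^{-y}\zeta^p(y)\,dy$. We fix $\zeta$ so close to the indicator function of $(0,1)$ that
\begin{equation}\label{zeta}
\sigma_\alpha\sqrt{\gamma_2\gamma_4}\le\sqrt{6+5\alpha}\;\gamma_3 .
\end{equation}
Let $\zeta_\tau(x)=\zeta(x-\tau)$ and $w_\tau=\zeta_\tau v$. Notice that $\int e^\tau\zeta_\tau^p(x)\,d\tau=\gamma_pe^x$.

For $|z|<1$, the difference $G_{w_\tau}-\zeta_\tau^3(x)G_v$ is $O(|z|\Theta)$, and it vanishes unless $|x-\tau|\le2$. The region $|z|\ge1$ contributes $O(\int|w_\tau|^3dx)$ to $\cT(w_\tau)$. Hence \eqref{theta} and \eqref{SG} give
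\[
\int_\RR e^\tau\,\cT(w_\tau)\,d\tau=\gamma_3\cS+O(D\sqrt m).
\]
On the other hand,
\[
\Lambda^\alpha w_\tau=\zeta_\tau Q+\int_\RR j(x-y)\big(\zeta_\tau(x)-\zeta_\tau(y)\big)v(y)\,dy-k*w_\tau ,
\]
and the last two terms are bounded in $L^2(\RR)$ by $C\|v\|_{L^2(\tau-1,\tau+2)}$. It follows that
\[
\Big(\int_\RR e^\tau\|\Lambda^\alpha w_\tau\|_{L^2}^2d\tau\Big)^{1/2}\le\sqrt{\gamma_2}\,\|Q\|+C\sqrt m,\qquad
\int_\RR e^\tau\big\|\tfrac12w_\tau^2\big\|_{L^2}^2d\tau=\gamma_4\|f\|^2 .
\]
We apply Lemma~\ref{cubic} to each $w_\tau$, and then the Cauchy-Schwarz inequality in $\tau$. By \eqref{zeta}, we get
\[
\cS\le\sqrt{6+5\alpha}\,\|f\|\,\|Q\|+CD\sqrt m .
\]
Together with \eqref{dI}, this proves the lemma.
\end{proof}

\section{Finite time blow-up}\label{sec:blowup}
The three estimates of Section~\ref{sec:weighted} combine into a coercive expression whenever $W\ge0$. This is a statement about three vectors in a Hilbert space.

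\begin{lem}\label{algebra}
There is a constant $c_1>0$ such that, if $0\le b\le2a/3$, then
\begin{multline*}
\big\langle f-Q,\;f-(1+\alpha)Q\big\rangle-\frac1m\Big(\frac23a-b\Big)\Big(\frac43a-(1+\alpha)b\Big)\\
+\frac15\Big[\frac23\|f\|^2+2\langle f,Q\rangle-\sqrt{6+5\alpha}\,\|f\|\,\|Q\|\Big]\ge c_1D^2 .
\end{multline*}
\end{lem}
\begin{proof}
The inequality is unchanged if we multiply $v$ by a positive constant and keep $f$ and $Q$ fixed, so we may take $m=1$. Write $f=av+f_\perp$ and $Q=bv+Q_\perp$, with $f_\perp$ and $Q_\perp$ orthogonal to $v$. We use
\[
\sqrt{6+5\alpha}\,\|f\|\,\|Q\|\le\frac65\|f\|^2+\frac{5(6+5\alpha)}{24}\|Q\|^2
\]
and
\[
(a-b)\big(a-(1+\alpha)b\big)-\Big(\frac23a-b\Big)\Big(\frac43a-(1+\alpha)b\Big)=\frac{a^2}9-\frac\alpha3ab .
\]
The left-hand side in the lemma is then at least $J_1+J_2$, where
\begin{align*}
J_1&=\frac{67}{75}\|f_\perp\|^2-\Big(\frac85+\alpha\Big)\langle f_\perp,Q_\perp\rangle+\frac{18+19\alpha}{24}\|Q_\perp\|^2,\\
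J_2&=\frac{a^2}{225}+\Big(\frac25-\frac\alpha3\Big)ab-\frac{6+5\alpha}{24}\,b^2 .
\end{align*}
The form $J_1$ is positive definite, because for $\alpha\le1/5$
\[
4\cdot\frac{67}{75}\cdot\frac{18+19\alpha}{24}-\Big(\frac85+\alpha\Big)^2=\frac3{25}-\frac{167}{450}\alpha-\alpha^2\ge\frac{13}{2250}.
\]
Since $b^2\le\frac23ab$ and $\frac25-\frac\alpha3\ge\frac{6+5\alpha}{36}$, we also have $J_2\ge a^2/225\ge(a^2+b^2)/325$.
\end{proof}

We can now prove a quantitative criterion for blow-up.

\begin{teo}\label{criterion}
Let $0<\alpha\le1/5$. There are constants $V_*$ and $C_*$, depending only on $\alpha$, with the following property. Suppose that $u_0=v_0+r_0$, where $v_0,r_0\in H^2(\RR)$, $v_0\ne0$, and $v_0$ vanishes for large positive $x$. If
\begin{equation}\label{V0}
V_0:=\frac{\int e^x\big(\frac16v_0^3-\frac12v_0Lv_0\big)dx}{\int e^xv_0^2\,dx}>V_*\big(1+\|v_0\|_{L^2}+\|r_0\|_{H^2}\big),
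\end{equation}
then the lifespan of the solution of \eqref{fKdV} satisfies $T_*\le C_*/V_0$.
\end{teo}
\begin{proof}
\textbf{Step 1: A Riccati inequality.} Assume first that $v_0,r_0\in H^\infty$, and let $v$, $r$, $M$, $T$ be as in Lemma~\ref{split}. Since $m>0$, the functions
\[
V=\frac Wm,\qquad Y=\frac{W+I/10}{m}
\]
are $C^1$ on $[0,T)$, and $V(0)=V_0$. By Lemma~\ref{background}, $|Y-V|\le C_0M$ for some constant $C_0$. From \eqref{mass} and \eqref{lower},
\[
2Y\frac{dm}{dt}=\frac1m\Big(\frac23a-b\Big)\Big(\frac43a-(1+\alpha)b\Big)+O(R).
\]
When $V\ge0$ we have $0\le b\le2a/3$, so Lemmas~\ref{balance}, \ref{background} and \ref{algebra} give
\[
2m\frac{dY}{dt}=2\frac{dW}{dt}+\frac15\frac{dI}{dt}-2Y\frac{dm}{dt}\ge c_1D^2-C_1R
\]
for some constant $C_1$. Moreover, $D\ge a/\sqrt m\ge3V\sqrt m$.

Let $V_1=\max\{1,2C_0,2C_1/c_1\}$, and suppose that $V\ge V_1M$. Then
\[
R\le\Big(\frac{M}{3V}+\frac{M^2}{9V^2}\Big)D^2\le\frac{D^2}{V_1},\qquad \frac V2\le Y\le\frac{3V}2 ,
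\]
and therefore
\begin{equation}\label{riccati}
\frac{dY}{dt}\ge\frac{c_1D^2}{4m}\ge\frac94c_1V^2\ge c_1Y^2 .
\end{equation}

\textbf{Step 2: Smooth data.} We take $V_*=\max\{4V_1,2/(c_1t_1)\}$. Then $Y(0)\ge V_0/2>2V_1M$. As long as $Y\ge2V_1M$, we have $V\ge V_1M$, and $Y$ increases by \eqref{riccati}. Hence \eqref{riccati} holds on all of $[0,T)$. Since $Y$ is finite on this interval,
\[
T\le\frac1{c_1Y(0)}\le\frac2{c_1V_0}<\frac{t_1}M .
\]
Thus $T=T_*$, and the claim holds with $C_*=2/c_1$.

\textbf{Step 3: Data in $H^2$.} We regularize $v_0$ and $r_0$ with a compactly supported mollifier. Both sides of \eqref{V0} converge as the regularization is removed, so Step 2 applies to the approximate data. The result follows from the lower semicontinuity of the lifespan in Lemma~\ref{local}.
\end{proof}

The scaling symmetry turns \eqref{V0} into a condition on the sign of the energy. This is our main result.

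\begin{teo}\label{negative}
Let $0<\alpha\le1/5$. Suppose that $u_0\in H^2(\RR)$ satisfies $E(u_0)<0$ and
\begin{equation}\label{decay}
\int_0^\infty\big(x^2|u_0'|^2+x^4|u_0''|^2\big)dx<\infty .
\end{equation}
Then the solution of \eqref{fKdV} blows up in finite time:
\[
T_*<\infty,\qquad\int_0^{T_*}\|\pax u(t)\|_{L^\infty}\,dt=\infty .
\]
The same conclusion holds, with a uniform bound on $T_*$, for all initial data in a neighborhood of $u_0$ in $H^2(\RR)$.
\end{teo}
\begin{proof}
Let $u_0^\lambda(x)=\lambda^{-\alpha}u_0(x/\lambda)$, with $0<\lambda\le1$. Fix a smooth function $0\le\theta\le1$ with $\theta=1$ for $x\le1$ and $\theta=0$ for $x\ge2$, and set
\[
v_0=\theta u_0^\lambda,\qquad r_0=(1-\theta)u_0^\lambda .
\]
Since $\lambda^{-1}<x$ on the region of integration below, \eqref{decay} gives
\begin{equation}\label{small}
\|v_0\|_{L^2}^2+\|r_0\|_{H^2}^2\le\lambda^{1-2\alpha}\Big(\|u_0\|_{L^2}^2+C\sum_{i=0}^2\lambda^{-2i}\int_{1/\lambda}^\infty|u_0^{(i)}|^2dx\Big)\le C(u_0)\lambda^{1-2\alpha}.
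\end{equation}
Next, we rescale the integrals that define $m$, $a$ and $K$ for $v_0$. The weights become $e^{\lambda x}$ and $e^{\lambda y}$, which are bounded on the supports of the integrands. Also,
\[
|\theta(\lambda x)u_0(x)-\theta(\lambda y)u_0(y)|\le|\delta u_0|+C|u_0(y)|\min\{1,|z|\}.
\]
By dominated convergence and Lemma~\ref{kernel}, as $\lambda\to0$,
\begin{gather*}
m=\lambda^{1-2\alpha}\big(\|u_0\|_{L^2}^2+o(1)\big),\qquad a=\lambda^{1-3\alpha}\Big(\frac12\int_\RR u_0^3\,dx+o(1)\Big),\\
K=\lambda^{1-3\alpha}\big(\|\Lambda^{\alpha/2}u_0\|_{L^2}^2+o(1)\big).
\end{gather*}
Using \eqref{bK}, we conclude that
\[
V_0=\lambda^{-\alpha}\Big(-\frac{E(u_0)}{\|u_0\|_{L^2}^2}+o(1)\Big)\longrightarrow+\infty .
\]
In view of \eqref{small}, condition \eqref{V0} holds for some small $\lambda$. Theorem~\ref{criterion} and \eqref{scaling} show that $T_*\le C_*\lambda^{-1-\alpha}/V_0$, and Lemma~\ref{local} gives the divergence of the integral.

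For this fixed $\lambda$, a small $H^2$ perturbation of $u_0$ can be added to $r_0$ after rescaling. This does not change $V_0$, and it preserves the strict inequality \eqref{V0}.
\end{proof}

\begin{corol}\label{large}
Let $0<\alpha\le1/5$, and suppose that $U\in H^2(\RR)$ satisfies \eqref{decay} and $\int U^3dx>0$. There are constants $c,C>0$, depending on $U$ and $\alpha$, such that for all large $A$ the solution with $u_0=AU$ has lifespan
\[
c/A\le T_*\le C/A .
\]
\end{corol}
\begin{proof}
The lower bound follows from \eqref{H2}. For the upper bound, we split $u_0^\lambda$ as in the previous proof. By \eqref{small}, $M\le1+C(U)A\lambda^{1/2-\alpha}$. In $V_0=a/(3m)-b/(2m)$, the second term is independent of $A$. The first is
\[
A\lambda^{-\alpha}\Big(\frac{\int U^3dx}{6\int U^2dx}+o(1)\Big)\qquad\mbox{as $\lambda\to0$},
\]
where $o(1)$ is independent of $A$. We first fix $\lambda$ small and then take $A$ large. Then \eqref{V0} holds and $V_0\ge c(U)A$, so Theorem~\ref{criterion} applies.
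\end{proof}

We end with a comment on the range \eqref{range}. The number $1/5$ comes from Lemmas~\ref{cubic} and \ref{algebra}, and it is not optimal for these estimates. However, when $f=Q$ the lower bound in Lemma~\ref{background} is positive only if the constant in Lemma~\ref{cubic} is less than $8/3$. Formally, $f=Q$ holds for the singular stationary solution of \eqref{fKdV} proportional to $|x|^{-\alpha}$, which is critical in $L^4$ at $\alpha=1/4$. We therefore expect that a further idea is needed for $\alpha\ge1/4$.

\appendix
\section{Auxiliary results}
Two standard results are quoted here for reference. The first is the singular integral form of the fractional Laplacian (see \cite{DPV}).

\begin{lem}\label{kernel}
Let $0<s<1$ and
\[
c_s=\frac{s\,2^{s-1}\,\Gamma((1+s)/2)}{\sqrt\pi\,\Gamma(1-s/2)} .
\]
For $w\in H^2(\RR)$,
\[
\Lambda^sw(x)=c_s\int_\RR\frac{w(x)-w(y)}{|x-y|^{1+s}}\,dy,\qquad
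\|\Lambda^{s/2}w\|_{L^2}^2=\frac{c_s}2\iint\frac{(w(x)-w(y))^2}{|x-y|^{1+s}}\,dxdy .
\]
\end{lem}

The second is the classical local theory (see \cite{ABFS,LPS}). It follows from the energy method, which uses only that the linear term is a skew-adjoint Fourier multiplier.

\begin{lem}\label{local}
For $u_0\in H^2(\RR)$, problem \eqref{fKdV} has a unique maximal solution $u\in C([0,T_*),H^2)$, and its $L^2$-norm is constant. The lifespan $T_*$ is a lower semicontinuous function of $u_0\in H^2$. If $T_*<\infty$, then $\int_0^{T_*}\|\pax u\|_{L^\infty}dt=\infty$. If $u_0\in H^\infty$, then $u\in C^1([0,T_*),H^n)$ for every $n$.

More generally, let $\mathcal L$ be $\Lambda^\alpha$ or $L$, and let $F\in C([0,T_0),H^n)$ for every $n$. Then the equation $\pat w+w\pax w=\pax\mathcal Lw+F$ with data in $H^\infty$ has a unique smooth solution. It continues in $[0,T_0)$ as long as its $H^2$-norm stays bounded, and
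\begin{equation}\label{H2}
\frac{d}{dt}\|w\|_{H^2}\le C\|w\|_{H^2}^2+\|F\|_{H^2}.
\end{equation}
\end{lem}

\end{document}
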